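\documentclass[12pt]{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\D}{\mathcal{D}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\inn}{int}
\DeclareMathOperator{\least}{least}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pen}{Pen}

\title{Enumerating Even Cycles of Every Fixed Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yuster and Zwick proved that $O(n^2)$ time suffices to find a $2k$-cycle in an $n$-vertex graph, for every fixed $k$. Listing $t$ such cycles in $\tO(n^2+t)$ time is folklore for $k=2$. It was achieved for $k=3$ by Jin, Vassilevska Williams, and Zhou, and recently for $k\le 8$ by Stern and Zamir, whose method provably stops there. We settle all remaining lengths, without randomization and without logarithmic factors: for \emph{every} fixed $k$, the $2k$-cycles can be enumerated deterministically with $O(n^2)$ preprocessing time and $O(1)$ delay.

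For $6$-cycles in graphs with $m$ edges, we also obtain $O(1)$ delay after $O(m^{3/2})$ preprocessing time. This improves the listing bound $\tO(m^{8/5}+t)$ of Vassilevska Williams and Westover. The exponent $3/2$ was known to follow from the Unbalanced Supersaturation Conjecture, which we show to be false.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Finding the cycles of a given length is among the most basic subgraph problems, and it comes in three forms of increasing strength. A \emph{detection} algorithm decides whether there is such a cycle. A \emph{listing} algorithm receives a threshold $t$ and returns $t$ different cycles, or all of them when there are fewer. An \emph{enumeration} algorithm has a preprocessing phase, after which it outputs each cycle once; its \emph{delay} is the longest wait for the next output or for termination. We study the last two problems for cycles of constant length in undirected graphs.

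For even lengths, detection has fast combinatorial algorithms. Yuster and Zwick~\cite{YZ} find a $C_{2k}$ in an $n$-vertex graph in $O(n^2)$ time, and Dahlgaard, Knudsen, and St\"ockel~\cite{DKS} find one in an $m$-edge graph in $O(m^{2k/(k+1)})$ time. It is natural to ask whether listing costs only an additional $O(t)$.

For $4$-cycles the answer is positive in both parameters~\cite{AKLS,JX}. Jin, Vassilevska Williams, and Zhou~\cite{JVZ} listed $6$-cycles in $\tO(n^2+t)$ time and asked for the same bound for all even lengths. The closest work to ours is that of Stern and Zamir~\cite{SZ}, who gave a randomized algorithm with $\tO(n^2)$ preprocessing and $\tO(1)$ delay for $k\le 8$. For larger $k$ they obtain these bounds when all lengths in a range $[i,2k]$ with $i\le 4k/3$ are enumerated together, and they exhibit graphs on which their construction is too slow for $C_{18}$ alone. In terms of $m$, the bound $\tO(m^{2-1/k}+t)$ of Alon, Yuster, and Zwick~\cite{AYZ} was improved to $\tO(m^{8/5}+t)$ for $k=3$ by Vassilevska Williams and Westover~\cite{VW}, and to $\tO(m^{(2k^2-k+1)/(k^2+1)}+t)$ for all $k\ge3$ by Nakos, Ngo, and Panayi~\cite{NNP}.

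\subsection{Our Results}

Our main result answers the question of~\cite{JVZ} for every even length.

\begin{theorem*}[Even cycles of every length]
Let $k\ge2$ be fixed. The $2k$-cycles of an $n$-vertex graph can be enumerated by a deterministic algorithm with $O(n^2)$ preprocessing time and $O(1)$ worst-case delay. In particular, $t$ of them (or all, if there are fewer) can be listed in time
\[
O(n^2+t).
\]
The same bounds hold for the cycles whose length lies in $\Lambda$, for any fixed finite set of lengths $\Lambda$ whose largest element is even.
\end{theorem*}

This removes the restriction $k\le8$, the randomization, and the logarithmic factors from the main theorem of~\cite{SZ}. Taking $\Lambda=\{i,\dots,2k\}$ also removes the restriction $i\le4k/3$ from their theorem on ranges.

As in~\cite{SZ}, the cycles are assembled from a data structure that reports the paths between two given vertices. Ours works directly in the input graph, so color coding~\cite{CC} is not needed. Write $t_{2k}(G)$ for the number of $2k$-cycles in $G$.

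\begin{theorem*}[Path reporting]
Let $k\ge2$ be fixed. Any graph $G$ can be preprocessed deterministically in time
\[
O(n^2+t_{2k}(G))
\]
so that, given vertices $u\ne v$, a length $j\le k$, and a set $X$ of at most $k$ vertices, the $p$ simple paths of length $j$ from $u$ to $v$ with no internal vertex in $X$ can be reported in time $O(1+p)$.
\end{theorem*}

The odd-cycle bound of~\cite{SZ} then extends to all $k$ as well.

\begin{theorem*}[Odd and shorter cycles]
For fixed $3\le\ell\le2k$, one can deterministically list $t$ cycles of length $\ell$ (or all, if there are fewer) in time $O(n^2+t_{2k}(G)+t)$.
\end{theorem*}

Our last algorithm closes the gap between the detection bound of~\cite{DKS} and the listing bounds of~\cite{VW,NNP} in the first open case.

\begin{theorem*}[$6$-cycles in sparse graphs]
The $6$-cycles of a graph with $m$ edges and no isolated vertices can be enumerated deterministically with $O(m^{3/2})$ preprocessing time and $O(1)$ delay. In particular, they can be listed in time $O(m^{3/2}+t)$.
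\end{theorem*}

Jin and Zhou observed that their Unbalanced Supersaturation Conjecture would give $\tO(m^{2k/(k+1)}+t)$ listing for all $k$; see~\cite{VW}. We disprove the conjecture for $k=3$. Whether that running time is attainable for $k\ge4$ remains open.

\subsection{Overview and Organization}

Section~\ref{sec:red} reduces enumeration to listing, and listing to path reporting. It follows the plan of~\cite{SZ}, with reductions that lose only constant factors.

Section~\ref{sec:con} builds the data structure. When two vertices are joined by many paths, the construction of~\cite{SZ} replaces these paths by one auxiliary edge. Its analysis then has to form a cycle of length exactly $2k$ from edges that stand for long paths, and this can be impossible for reasons of divisibility. We create no auxiliary edges. For each pair of vertices we select a constant number of \emph{canonical} paths by a lexicographic rule, which ensures that subpaths of canonical paths are canonical. We store the \emph{locally canonical} paths, those whose proper subpaths are all canonical. Any other path can be reached from a canonical one by repeatedly substituting stored paths for subpaths.

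Three known ideas enter here. Locally canonical paths are modeled on the locally shortest paths of Demetrescu and Italiano~\cite{DI}. The canonical paths between two vertices form a representative family in the sense of Monien~\cite{Mon}. The substitutions, which resemble the use of the tables $R$ in~\cite{SZ}, are organized as a reverse search~\cite{AF}.

Section~\ref{sec:ana} shows that only $O(n^2+t_{2k}(G))$ paths are locally canonical. The reason is that, for fixed endpoints, each vertex is internal to only $O(1)$ of them. After pruning, we can therefore follow a stored path, continue by zigzagging along last edges of stored paths with the same start, and return along one more stored path. We adapt this argument from~\cite[Section~7.1]{SZ}; arguments of this kind go back to Faudree and Simonovits~\cite{FS}. In our setting each step of the zigzag is a single edge of $G$, so the total length can always be made exactly $2k$.

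Section~\ref{sec:sparse} treats $6$-cycles in sparse graphs, using the main theorem as a subroutine, and ends with the counterexample to the conjecture.

\section{Preliminaries}

The input is a simple undirected graph $G=(V,E)$ with $V=\{1,\dots,n\}$ and $m=|E|$, given by adjacency lists. The integer $k\ge2$ is fixed, and hidden constants depend only on $k$. We use the word RAM with $O(\log n)$-bit words. Radix sort orders $N$ vertex sequences of constant length in $O(n+N)$ time.

\paragraph{Paths:}
A \emph{$j$-path} from $p_0$ to $p_j$ is a sequence $P=(p_0,\dots,p_j)$ of distinct vertices in which consecutive vertices are adjacent. We always have $j\ge1$. Its vertex set is $V(P)$, and its set of internal vertices is $\inn(P)=\{p_1,\dots,p_{j-1}\}$. We say that $P$ \emph{avoids} a set $X$ if $\inn(P)\cap X=\emptyset$; the endpoints are allowed to lie in $X$. For $i<i'$, the subpath $(p_i,\dots,p_{i'})$ is denoted $P[i,i']$.

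\paragraph{Lexicographic Order:}
Paths of equal length are compared lexicographically. We write $\least_j(u,v;X)$ for the smallest $j$-path from $u$ to $v$ that avoids $X$, if there is one.

\paragraph{Cycles and Tours:}
For $\ell\ge3$, an \emph{$\ell$-tour} is a sequence of $\ell$ distinct vertices in which cyclically consecutive vertices are adjacent. Each $\ell$-cycle has exactly $2\ell$ tours. We represent a cycle by its smallest tour, so radix sort removes repetitions from a list of cycles. The number of $\ell$-cycles in $G$ is $t_\ell(G)$.

\paragraph{Streams:}
A \emph{stream} for a finite set $S$ is a procedure that emits only elements of $S$, each at least once and at most $O(1)$ times, and that never runs for more than $O(1)$ steps without emitting or halting.

\section{Reductions to Path Reporting}\label{sec:red}

Here we specify the data structure and derive the first three theorems of the introduction from its construction.

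\subsection{From Listing to Enumeration}

We use the doubling argument of~\cite[Theorem~3.1]{SZ}; see also~\cite{BFW} for general reductions between the two problems. Removing repetitions in batches keeps the delay constant. As in~\cite{SZ}, the algorithm stores the cycles it has output.

\begin{theorem}\label{thm:enum}
Let $S$ be a set of cycles of bounded length in $G$, and let $\tau\ge n$ be a known integer. Suppose that for every $t$ we can list $\min\{t,|S|\}$ distinct members of $S$ in time $O(\tau+t)$. Then $S$ can be enumerated with $O(\tau)$ preprocessing time and $O(1)$ delay.
\end{theorem}

\begin{proof}
Put $\tau_i=2^i\tau$. We compute disjoint batches $S_0,S_1,\dots$ with $|S_0\cup\dots\cup S_i|=\min\{\tau_i,|S|\}$. Preprocessing obtains $S_0$ by listing with threshold $\tau_0$.

Suppose $S_i$ is ready. If the batches so far contain fewer than $\tau_i$ cycles, they cover $S$, so we output $S_i$ and stop. Otherwise $|S_i|\ge\tau_i/2$. In this case we list with threshold $\tau_{i+1}$ and discard the members of earlier batches by radix sort. At least $\min\{\tau_{i+1},|S|\}-\tau_i$ cycles remain, and we take exactly this many as $S_{i+1}$. This computation has $O(\tau_i)=O(|S_i|)$ steps. Performing a suitable constant number of them after each output from $S_i$ completes it before $S_{i+1}$ is needed.
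\end{proof}

\subsection{The Data Structure and Cycle Listing}

\begin{definition}
A \emph{path-reporting data structure} $\D(G)$ answers the following queries for distinct vertices $u,v$ and $1\le j\le k$.
\begin{itemize}
\item $\texttt{representatives}(u,v,j)$ returns, in $O(1)$ time, a set of $j$-paths from $u$ to $v$. For every $X$ with $|X|\le k$, if some $j$-path from $u$ to $v$ avoids $X$, then some returned path does.
\item $\texttt{all-paths}(u,v,j,X)$, for $|X|\le k$, is a stream for the set of $j$-paths from $u$ to $v$ that avoid $X$. Exactly one emission of each path is marked.
\end{itemize}
\end{definition}

The next theorem is proved in Sections~\ref{sec:con} and~\ref{sec:ana}.

\begin{theorem}\label{thm:construct}
There is a deterministic algorithm $\texttt{construct}(G,t)$, where $t$ is a positive integer or $\infty$, that runs in time $O(n^2+\min\{t,t_{2k}(G)\})$ and returns either $\D(G)$ or $t$ distinct $2k$-cycles of $G$.
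\end{theorem}

Taking $t=\infty$ and keeping only the marked emissions gives the path-reporting theorem of the introduction. The data structure of~\cite{SZ} corresponds to the case where $G$ has $k+1$ layers, $j=k$, and $X=\emptyset$.

\begin{theorem}\label{thm:list}
Given $\D(G)$ and $3\le\ell\le2k$, we can list $\min\{t,t_\ell(G)\}$ distinct $\ell$-cycles in time $O(n^2+t)$.
\end{theorem}

\begin{proof}
Let $h=\lceil\ell/2\rceil$ and $h'=\lfloor\ell/2\rfloor$. For every ordered pair $u\ne v$, run the following nested loops.
\begin{quote}
For each $R$ in $\texttt{representatives}(v,u,h')$,\\
\hspace*{1em}for each $P$ emitted by $\texttt{all-paths}(u,v,h,\inn(R))$,\\
\hspace*{2em}for each $Q$ emitted by $\texttt{all-paths}(v,u,h',\inn(P))$,\\
\hspace*{3em}emit the tour formed by $P$ followed by $Q$.
\end{quote}
The paths $P$ and $Q$ have disjoint interiors, so they do form an $\ell$-tour. Conversely, each $\ell$-tour splits uniquely into an $h$-path $P$ followed by an $h'$-path $Q$. Since $Q$ avoids $\inn(P)$, so does some representative $R$. Then $P$ avoids $\inn(R)$, and the tour is emitted. There are $O(1)$ representatives, and streams repeat an element $O(1)$ times. Hence each cycle is emitted at most $r$ times, for a constant $r$.

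The innermost loop is never empty, because $R$ is a valid choice of $Q$. So when $N$ tours have been emitted, the time used is $O(n^2+N)$. We stop after $rt$ emissions or when the loops end, remove repetitions, and keep at most $t$ cycles.
\end{proof}

\subsection{Even Cycles, Sets of Lengths, and Odd Cycles}

\begin{corollary}\label{cor:main}
Let $\Lambda\subseteq\{3,\dots,2k\}$ contain $2k$. The cycles with length in $\Lambda$ can be listed in time $O(n^2+t)$, and enumerated with $O(n^2)$ preprocessing time and $O(1)$ delay.
\end{corollary}

\begin{proof}
Run $\texttt{construct}(G,t)$. If it returns $t$ cycles, output them. Otherwise apply Theorem~\ref{thm:list} to each $\ell\in\Lambda$ and keep at most $t$ of the cycles found. Enumeration follows from Theorem~\ref{thm:enum} with $\tau=n^2$.
\end{proof}

\begin{corollary}
For $3\le\ell\le2k$, the $\ell$-cycles can be listed in time $O(n^2+t_{2k}(G)+t)$.
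\end{corollary}

\begin{proof}
Run $\texttt{construct}(G,\infty)$ and apply Theorem~\ref{thm:list}.
\end{proof}

\section{Constructing \texorpdfstring{$\D$}{D} for Every \texorpdfstring{$k$}{k}}\label{sec:con}

We first define the stored paths, then compute them, and then answer the queries. Throughout this section and the next,
\[
b=k^{2k},\qquad c=kb^2,\qquad d=2kc+1 .
\]

\subsection{Canonical and Locally Canonical Paths}

\begin{definition}
Let $1\le j\le k$. A $j$-path $P$ from $u$ to $v$ is \emph{canonical} if $P=\least_j(u,v;X)$ for some set $X$ with $|X|\le2k-j$. It is \emph{locally canonical} if $j=1$, or if both $P[0,j-1]$ and $P[1,j]$ are canonical.
\end{definition}

Let $K_j$ be the set of canonical $j$-paths and $L_j$ the set of locally canonical $j$-paths. Their members from $u$ to $v$ form the lists $K_j[u,v]$ and $L_j[u,v]$. Both $K_1$ and $L_1$ consist of all $1$-paths.

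The bound on $|X|$ grows as the path gets shorter. This is what makes the following lemma true.

\begin{lemma}\label{lem:hered}
Every subpath of a canonical path is canonical. Consequently $K_j\subseteq L_j$, and every proper subpath of a locally canonical path is canonical.
\end{lemma}

\begin{proof}
It suffices to consider deleting one endpoint. Let $P=(p_0,\dots,p_j)=\least_j(p_0,p_j;X)$ with $j\ge2$ and $|X|\le2k-j$. The set $X'=X\cup\{p_j\}$ has size at most $2k-(j-1)$, and $P[0,j-1]$ avoids it. Suppose that a smaller $(j-1)$-path $Q$ from $p_0$ to $p_{j-1}$ avoids $X'$. Then $p_j\notin V(Q)$, so appending $p_j$ to $Q$ gives a $j$-path. This path avoids $X$, since $p_{j-1}\notin X$, and it is smaller than $P$. This is a contradiction, so $P[0,j-1]=\least_{j-1}(p_0,p_{j-1};X')$.

For $P[1,j]$, use $X\cup\{p_0\}$ and prepend $p_0$ in the same way.
\end{proof}

The next lemma is the usual branching construction of representative families; compare~\cite{Mon}.

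\begin{lemma}\label{lem:few}
For all $u,v,j$ we have $|K_j[u,v]|\le b$. Given $L_j[u,v]$, we can compute $K_j[u,v]$ in time $O(1+|L_j[u,v]|)$.
\end{lemma}

\begin{proof}
Build a rooted tree whose nodes are labeled by vertex sets, starting from a root labeled $\emptyset$. At a node labeled $X$, let $P_X=\least_j(u,v;X)$. If $P_X$ exists and $|X|<2k-j$, create a child labeled $X\cup\{x\}$ for each $x\in\inn(P_X)$. The depth is less than $2k$ and each node has fewer than $k$ children, so there are at most $b$ nodes. Every $P_X$ is canonical and therefore lies in $L_j[u,v]$. One scan of that list finds it or shows that it does not exist.

It remains to show that each canonical path $P=\least_j(u,v;Y)$, with $|Y|\le2k-j$, occurs in the tree. Take a deepest node whose label $X$ is contained in $Y$. As $P$ avoids $X$, the path $P_X$ exists and $P_X\le P$. If $P_X$ had an internal vertex $x\in Y$, then $x\notin X$ and $|X|<|Y|$, so $X\cup\{x\}\subseteq Y$ would label a deeper node. Thus $P_X$ avoids $Y$, which gives $P\le P_X$. Hence $P=P_X$.
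\end{proof}

A list $L_j[u,v]$ can be long, but its paths are nearly disjoint.

\begin{lemma}\label{lem:spread}
Each vertex is internal to at most $c$ paths of $L_j[u,v]$. Hence all but at most $c|X|$ paths of $L_j[u,v]$ avoid a given set $X$.
\end{lemma}

\begin{proof}
Suppose $P\in L_j[u,v]$ has $p_i=x$ with $0<i<j$. By Lemma~\ref{lem:hered}, $P[0,i]\in K_i[u,x]$ and $P[i,j]\in K_{j-i}[x,v]$. Lemma~\ref{lem:few} leaves at most $b^2$ possibilities for each of the fewer than $k$ values of $i$.
\end{proof}

\subsection{Construction of the Tables}

The structure $\D(G)$ consists of the lists $K_j[u,v]$ and $L_j[u,v]$ for $1\le j\le k$, kept in $n\times n$ tables. We compute them in order of increasing $j$. Lemma~\ref{lem:few} gives $K_j$ from $L_j$ in time $O(n^2+|L_j|)$. To get $L_j$ from $K_{j-1}$ we use a sort-and-merge join, as in~\cite{SZ}.

\begin{lemma}\label{lem:join}
Let $2\le j\le k$. Given $K_{j-1}$, the paths of $L_j$ can be generated without repetition so that, whenever $N$ paths have been generated, the time used is $O(n^2+N)$.
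\end{lemma}

\begin{proof}
For a sequence $M$ of $j-1$ vertices, let $A_M=\{u:(u,M)\in K_{j-1}\}$ and $A'_M=\{v:(M,v)\in K_{j-1}\}$. Since $|K_{j-1}|\le bn^2$, radix sort finds in $O(n^2)$ time all $M$ for which both sets are nonempty, together with the sets. By definition,
\[
L_j=\{(u,M,v): u\in A_M,\ v\in A'_M,\ u\ne v\}.
\]
We run through the products $A_M\times A'_M$ and skip the pairs with $u=v$. At most $\sum_M|A_M|\le bn^2$ pairs are skipped.
\end{proof}

\subsection{Answering the Queries}

\begin{theorem}\label{thm:queries}
The tables $K_j,L_j$ for $1\le j\le k$ form a path-reporting data structure.
\end{theorem}

\begin{proof}
The query $\texttt{representatives}(u,v,j)$ returns $K_j[u,v]$. This is correct because $k\le2k-j$, so $\least_j(u,v;X)$ is canonical whenever it exists and $|X|\le k$.

Now fix a query $\texttt{all-paths}(u,v,j,X)$, and let $\mathcal P$ be the set of $j$-paths from $u$ to $v$ that avoid $X$.

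\paragraph{Substitutions:}
A \emph{window} is an interval $I=[i,i']$ with $0\le i<i'\le j$, and its length is $|I|=i'-i$. There are at most $k^2$ windows. For $P=(p_0,\dots,p_j)\in\mathcal P$, put
\[
X_I(P)=X\cup\bigl(V(P)\setminus V(P[I])\bigr).
\]
This set has size at most $k+j-|I|\le2k-|I|$, and $P[I]$ avoids it. For an $|I|$-path $Q$ from $p_i$ to $p_{i'}$, let $P[I\gets Q]$ be the sequence obtained by substituting $Q$ for $P[I]$. It belongs to $\mathcal P$ exactly when $Q$ avoids $X_I(P)$. Define
\[
\pi_I(P)=P\bigl[I\gets\least_{|I|}(p_i,p_{i'};X_I(P))\bigr].
\]
The substituted path is canonical, so $\pi_I(P)$ can be computed in $O(1)$ time from $K_{|I|}[p_i,p_{i'}]$. Note that $\pi_I(P)$ does not depend on the internal vertices of $P[I]$.

\paragraph{A Forest on $\mathcal P$:}
If $P\in\mathcal P$ is not canonical, let $I(P)$ be the leftmost among the shortest windows $I$ for which $P[I]$ is not canonical. The tables give $I(P)$ in $O(1)$ time. By minimality, $P[I(P)]$ is locally canonical. Call $\pi_{I(P)}(P)$ the \emph{parent} of $P$. The parent is lexicographically at most $P$, and it differs from $P$ because its subpath on $I(P)$ is canonical. So it is strictly smaller. The parent relation is therefore a forest on $\mathcal P$, whose roots are the at most $b$ canonical members of $\mathcal P$.

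\paragraph{The Algorithm:}
Put the roots on a stack. While the stack is nonempty, pop a path $P$ and emit it with a mark. Then, for each window $I=[i,i']$ with $\pi_I(P)=P$, scan $L_{|I|}[p_i,p_{i'}]$. For each $Q$ in this list that avoids $X_I(P)$:
\begin{enumerate}
\item emit $P'=P[I\gets Q]$ without a mark;
\item if $P'$ is not canonical and $I(P')=I$, push $P'$.
\end{enumerate}

\paragraph{Correctness:}
Whenever $P'$ is generated from $P$ through the window $I$, we have $\pi_I(P')=\pi_I(P)=P$. So every path pushed while processing $P$ is a child of $P$. Conversely, let $P'$ be a child of $P$ and let $I=I(P')$. Then $\pi_I(P)=P$, and $P'[I]$ is a locally canonical path avoiding $X_I(P')=X_I(P)$. So $P'$ is pushed, exactly once, while processing $P$. It follows that every member of $\mathcal P$ is popped, and emitted with a mark, exactly once.

\paragraph{Repetitions and Delay:}
A path $P'$ is generated through a window $I$ only while processing $\pi_I(P')$, and then at most once. Hence it is emitted at most $k^2+1$ times in all. By Lemma~\ref{lem:spread}, each scan rejects at most $2kc$ paths $Q$. Each pop causes an emission and is followed by at most $k^2$ scans. So the algorithm always emits or halts within $O(1)$ steps.
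\end{proof}

\section{Complexity Analysis}\label{sec:ana}

It remains to bound $|L_j|$. The proof is algorithmic, which lets us return cycles as soon as a table grows too large.

\subsection{Bounding the Number of Locally Canonical Paths}

\begin{theorem}\label{thm:size}
Let $2\le j\le k$. Given any set $\mathcal F\subseteq L_j$, we can find at least $(|\mathcal F|-2dn^2)/(4k)$ distinct $2k$-cycles in time $O(n^2+|\mathcal F|)$. In particular,
\[
|L_j|\le 2dn^2+4k\,t_{2k}(G).
\]
\end{theorem}

\begin{proof}
Place each path $(p_0,\dots,p_j)\in\mathcal F$ in two classes, $\End[p_0,p_j]$ and $\Pen[p_0,p_{j-1}]$. There are at most $2n^2$ classes. Since $j\ge2$, the penultimate vertex $p_{j-1}$ is internal.

\paragraph{Pruning:}
While some nonempty class has fewer than $d$ paths, delete its paths from $\mathcal F$ and from both of their classes. Each class is treated at most once, so at most $2dn^2$ paths are deleted. With doubly linked lists, counters, and a queue of small classes, this takes $O(n^2+|\mathcal F|)$ time.

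Every nonempty class now has at least $d=2kc+1$ paths. For any set $Y$ of at most $2k$ vertices, this has two consequences.
\begin{enumerate}
\item[(a)] A nonempty class $\End[a,z]$ contains a path that avoids $Y$. Indeed, by Lemma~\ref{lem:spread}, at most $2kc$ of its paths fail to do so.
\item[(b)] A nonempty class $\Pen[a,w]$ contains a path whose last vertex is outside $Y$. Indeed, its paths that end at a given $y\in Y$ lie in $L_j[a,y]$ and have $w$ as an internal vertex, so there are at most $c$ of them.
\end{enumerate}
In both cases a suitable path is among the first $d$ of the class, and is found in $O(1)$ time.

\paragraph{Extending a Path:}
Take a surviving path $P$, and let $a$ be its first vertex. Starting from $Z=P$, we maintain a path $Z$ from $a$ to a vertex $z$ with $\End[a,z]\ne\emptyset$. We lengthen $Z$ by two edges as follows.

Apply (a) with $Y=V(Z)$, and let $w$ be the penultimate vertex of the path obtained. Then $w$ is adjacent to $z$, it is not on $Z$, and $\Pen[a,w]\ne\emptyset$. Next apply (b) to $\Pen[a,w]$ with $Y=V(Z)\cup\{w\}$, and let $z'$ be the last vertex of the path obtained. Then $z'$ is adjacent to $w$, it is outside $Y$, and $\End[a,z']\ne\emptyset$. Append $w$ and $z'$ to $Z$.

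After $k-j$ such steps, $Z$ has length $2k-j$. Every set $Y$ used has at most $2k-j+1\le2k$ vertices, as required.

\paragraph{Closing the Cycle:}
Apply (a) once more, to the final endpoint $z$ and $Y=V(Z)$. This gives a $j$-path from $a$ to $z$ with no internal vertex on $Z$. Following $Z$ and returning along this path yields a $2k$-tour whose first $j+1$ vertices are $P$.

Thus each surviving path gives a tour in $O(1)$ time, and different paths give different tours. A $2k$-cycle has $4k$ tours, so removing repetitions leaves the claimed number of cycles.
\end{proof}

\subsection{Bounding the Construction Time}

\begin{proof}[Proof of Theorem~\ref{thm:construct}]
Read $K_1=L_1$ from the graph. For $j=2,\dots,k$, generate $L_j$ by Lemma~\ref{lem:join}. If the number of generated paths reaches $2dn^2+4kt$, stop and apply Theorem~\ref{thm:size} to them; this gives at least $t$ distinct $2k$-cycles, of which we return $t$. Otherwise compute $K_j$ by Lemma~\ref{lem:few} and continue. If all rounds finish, we have $\D(G)$ by Theorem~\ref{thm:queries}.

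By the stopping rule and Theorem~\ref{thm:size}, a round generates at most $2dn^2+4k\min\{t,t_{2k}(G)\}$ paths. Its time is linear in this quantity, and there are fewer than $k$ rounds.
\end{proof}

This completes the proof of the main theorem.

\section{Listing \texorpdfstring{$6$}{6}-Cycles in Sparse Graphs}\label{sec:sparse}

In this section $G$ has no isolated vertices, so $n\le2m$. As in~\cite{DKS,VW}, we insert the vertices one at a time and search the neighborhood of each new vertex. Those papers order the vertices by degree and count walks. We use a different order and count only pairs of endpoints, by a charging argument in the style of Chiba and Nishizeki~\cite{CN}.

We need two published results. The first is due to Simonovits; a proof is given by Jiang and Yepremyan.

\begin{theorem}[\cite{JY}]\label{thm:super}
There are constants $C_0,\gamma>0$ such that every graph with $n'$ vertices and $m'\ge C_0(n')^{4/3}$ edges has at least $\gamma(m'/n')^6$ cycles of length $6$.
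\end{theorem}

\begin{theorem}[Bagan, Durand, and Grandjean~\cite{BDG}]\label{thm:bdg}
Fix an acyclic conjunctive query without quantified variables, together with any set of constraints $x\ne y$ between its variables. The answers that satisfy the constraints can be enumerated deterministically with constant delay, after preprocessing linear in the size of the database.
\end{theorem}

For a vertex $a$ of a graph $H$, let $N$ be its neighborhood and let $E'$ be the edge relation of $H-a$. We apply Theorem~\ref{thm:bdg} to the query
\[
N(x_1)\wedge E'(x_1,x_2)\wedge E'(x_2,x_3)\wedge E'(x_3,x_4)\wedge E'(x_4,x_5)\wedge N(x_5),
\]
with all variables required to be distinct. After linear preprocessing, this emits every $6$-cycle of $H$ through $a$ exactly twice, with constant delay.

\subsection{Bounding the Number of Siblings}

Throughout this subsection, $\alpha$ is a positive integer and $F$ is a graph with at most $\alpha^4$ edges and $t_6(F)\le\alpha^6$. Its edges are oriented so that every out-neighborhood $N^+(v)$ has size at most $\alpha$. Two distinct vertices are \emph{siblings} if they have a common in-neighbor. These are the pairs joined in a fraternal augmentation~\cite{NO}. Our goal is to show that the graph of siblings has degeneracy $O(\alpha^2)$.

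We begin with an auxiliary count. A \emph{wedge} of an arc $e=(s\to u)$ is a pair $(r,u')$ with $u'\in N^+(s)\setminus\{u\}$ and $u,u'\in N^+(r)$. We call $u'$ its \emph{tip}. If $e$ has wedges, fix a most frequent tip $u^*(e)$. Let $f(e)$ be the number of wedges of $e$ with any other tip, and put $f(e)=0$ if $e$ has no wedges.

\begin{lemma}\label{lem:wedge}
$\sum_e f(e)\le9\alpha^5$.
\end{lemma}

\begin{proof}
Let $e=(s\to u)$ have $g$ wedges, so $g\ge f(e)$. There are at least $g f(e)$ ordered pairs of wedges $(r',u'),(r'',u'')$ with $u'\ne u''$. For such a pair, $(u,r',u',s,u'',r'')$ is a $6$-tour unless $r'\in\{s,u''\}$ or $r''\in\{s,u',r'\}$.

At most $\alpha$ wedges of $e$ have a given first coordinate. So the first exception excludes at most $2\alpha g$ pairs, and the second at most $3\alpha g$. Writing $f^+(e)=\max\{f(e)-5\alpha,0\}$, we obtain at least $gf^+(e)\ge f^+(e)^2$ tours.

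A tour determines $e$ and both wedges, so $\sum_e f^+(e)^2\le12\alpha^6$. By Cauchy--Schwarz, $\sum_e f^+(e)\le\sqrt{12\alpha^{10}}\le4\alpha^5$. Adding $5\alpha$ for each of the at most $\alpha^4$ arcs proves the lemma.
\end{proof}

\begin{theorem}\label{thm:sib}
Every nonempty set $U\subseteq V(F)$ contains a vertex with fewer than $4\alpha^2$ siblings in $U$.
\end{theorem}

\begin{proof}
Suppose not, and let $\delta=4\alpha^2$. For each $u\in U$ choose a set $\Gamma(u)\subseteq U$ of exactly $\delta$ siblings of $u$. For each $v\in\Gamma(u)$ choose a common in-neighbor $s(u,v)$. Put $U_r=N^+(r)\cap U$. Every pair $(u,v)$ with $v\in\Gamma(u)$ lies in some $U_r\times U_r$, so $\sum_r|U_r|^2\ge\delta|U|$.

We count the quadruples $(r,u,u',v)$ with $u,u'\in U_r$ and $v\in\Gamma(u)\cap\Gamma(u')$.

\paragraph{Lower Bound:}
For fixed $r$, let $x_v$ be the number of $u\in U_r$ with $v\in\Gamma(u)$. Then $\sum_{v\in U}x_v=\delta|U_r|$, so the number of quadruples starting with $r$ is $\sum_{v\in U}x_v^2\ge\delta^2|U_r|^2/|U|$. Summing over $r$ gives at least $\delta^3=64\alpha^6$ quadruples.

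\paragraph{Upper Bound:}
Given a quadruple, let $s=s(u,v)$ and $s'=s(u',v)$. The arc $s\to u$ has the wedge $(s,v)$, so $u^*=u^*(s\to u)$ is defined. The sequence $(r,u,s,v,s',u')$ is a closed walk with $v\notin\{u,u'\}$. Its only possible coincidences are $u'=u$, $u'=s$, $u=s'$, $r\in\{s,s',v\}$, and $s=s'$. So the following cases cover all quadruples.
\begin{enumerate}
\item $u'\in\{u,s,u^*\}$ or $u=s'$. In each of the first three alternatives, $(r,u,v)$ determines $u'$. In the fourth, $(r,u',v)$ determines $u$. Each alternative thus accounts for at most $\alpha^4\delta$ quadruples, for a total of $16\alpha^6$.
\item $r\in\{s,s',v\}$. Then $v\in N^+(r)\cup\{r\}$. Choosing the arc $r\to u$, then $u'$, then $v$, gives at most $\alpha^4\cdot\alpha(\alpha+1)\le2\alpha^6$ quadruples.
\item $s=s'$ and $u'\notin\{u,u^*\}$. Then $(r,u')$ is a wedge counted by $f(s\to u)$, and $v\in N^+(s)$. By Lemma~\ref{lem:wedge} there are at most $9\alpha^6$ such quadruples.
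\item The sequence is a $6$-tour. It determines the quadruple, so there are at most $12\alpha^6$ of these.
\end{enumerate}
The total is at most $39\alpha^6$, contradicting the lower bound.
\end{proof}

\subsection{The Vertex Order and the Algorithm}

Suppose that $m\le\alpha^4$ and that $G$ is oriented with out-degrees at most $\alpha$. Define
\[
\omega(v)=\deg(v)+\frac1\alpha\sum_{w\to v}\deg(w),
\]
where degrees are always taken in $G$. Each $w$ has at most $\alpha$ out-neighbors, so $\sum_v\omega(v)\le4m$. Order the vertices as $v_1,\dots,v_n$ by nondecreasing $\omega$. Let $G_i=G[\{v_1,\dots,v_i\}]$, let $B_i$ be the set of vertices at distance at most $2$ from $v_i$ in $G_i$, and put $\kappa_i=\sum_{w\in B_i}\deg(w)$.

\begin{lemma}\label{lem:cost}
If $t_6(G_p)\le\alpha^6$, then $\sum_{i\le p}\kappa_i\le32\alpha^6$.
\end{lemma}

\begin{proof}
We must sum $\deg(w)$ over the pairs $(a,w)$ with $a=v_i$, $i\le p$, and $w\in B_i$. Such a pair is determined by the set $\{a,w\}$, and it satisfies $\deg(w)\le\omega(w)\le\omega(a)$.

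Apply Theorem~\ref{thm:sib} to $F=G_p$, repeatedly removing the vertex it provides. This orients the graph of siblings with out-degrees below $4\alpha^2$. Let $D(x)$ consist of $x$, its out-neighbors in this orientation, and the vertices reached from $x$ by a directed path of length $1$ or $2$ in $G_p$. Then $|D(x)|\le1+4\alpha^2+\alpha+\alpha^2\le7\alpha^2$. The pairs with $w\in D(a)$ or $a\in D(w)$ contribute at most
\[
\sum_x|D(x)|\,\omega(x)\le28\alpha^2m.
\]

For every other pair, a $2$-path from $a$ to $w$ in $G_i$ must be oriented as $a\to r\gets w$. Since $r$ lies in $G_i$, we have $\sum_{w'\to r}\deg(w')\le\alpha\,\omega(r)\le\alpha\,\omega(a)$. Given $a$, there are at most $\alpha$ choices of $r$. These pairs therefore contribute at most $\sum_a\alpha^2\omega(a)\le4\alpha^2m$. The total is at most $32\alpha^2m\le32\alpha^6$.
\end{proof}

\begin{theorem}
We can deterministically list $\min\{t,t_6(G)\}$ distinct $6$-cycles in time $O(m^{3/2}+t)$. Consequently, the $6$-cycles can be enumerated with $O(m^{3/2})$ preprocessing time and $O(1)$ delay.
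\end{theorem}

\begin{proof}
Let $\alpha=\lceil C_1\max\{m^{1/4},t^{1/6}\}\rceil$ for a sufficiently large constant $C_1\ge1$. Then $\alpha^6=O(m^{3/2}+t)$. As long as some vertex has at most $\alpha$ remaining edges, orient these edges away from it and delete it. This takes $O(m)$ time.

\paragraph{Case 1: A nonempty graph remains.}
Let it have $n'$ vertices and $m'$ edges. Its minimum degree exceeds $\alpha$, so $m'/n'\ge\alpha/2$ and $n'\le2m/\alpha\le2\alpha^3/C_1^4$. For large $C_1$ this gives both $m'\ge C_0(n')^{4/3}$ and $\gamma(m'/n')^6\ge t$. By Theorem~\ref{thm:super}, the remaining graph has at least $t$ cycles of length $6$. Corollary~\ref{cor:main} lists $t$ of them in time $O((n')^2+t)=O(\alpha^6)$.

\paragraph{Case 2: All vertices are deleted.}
Now $G$ is oriented with out-degrees at most $\alpha$, and we compute the order $v_1,\dots,v_n$ in $O(m+n\log n)$ time. In round $i=1,\dots,n$, form the graph $H_i$ of the edges of $G_i$ with an endpoint in $B_i$. Breadth-first search builds $H_i$ and numbers its vertices consecutively in time $O(\kappa_i)$, using one array that is cleared after each round. Every $6$-cycle of $G_i$ through $v_i$ lies in $H_i$, and we emit these cycles using Theorem~\ref{thm:bdg}.

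In a complete run, each $6$-cycle of $G$ is emitted exactly twice, in the round of its last vertex. We stop after $2t$ emissions or after round $n$, remove repetitions, and keep at most $t$ cycles.

Let $p+1$ be the last round started. Fewer than $2t$ emissions preceded it, so $t_6(G_p)<t\le\alpha^6$. By Lemma~\ref{lem:cost} and the bound $\kappa_{p+1}\le2m$, the total time is $O(\alpha^6+m+t)=O(m^{3/2}+t)$.

Enumeration follows from Theorem~\ref{thm:enum} with $\tau=\lceil2m^{3/2}\rceil$.
\end{proof}

\subsection{The Unbalanced Supersaturation Conjecture Is False}

The conjecture of Jin and Zhou, as stated in~\cite{VW,NNP}, concerns a bipartite graph $G$ with parts $A,B$ and $m$ edges. It asserts that
\[
m\ge100k\Bigl(|A|+|B|+(|A||B|)^{\frac{k+1}{2k}}\Bigr)
\quad\Longrightarrow\quad
t_{2k}(G)=\Omega\Bigl(\frac{m^{2k}}{|A|^k|B|^k}\Bigr).
\]

\begin{theorem}
The conjecture is false for $k=3$.
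\end{theorem}

\begin{proof}
For every prime power $q$ there is a generalized quadrangle of order $(q,q^2)$; see~\cite{PT}. It has $(q+1)(q^3+1)$ points and $(q^2+1)(q^3+1)$ lines, each line has $q+1$ points, and its incidence graph has no $4$-cycle or $6$-cycle. Let $A$ be the set of points, let $B$ contain $q$ copies of each line, and join each copy to the points of its line. Then
\[
|A|=\Theta(q^4),\qquad|B|=\Theta(q^6),\qquad m=\Theta(q^7).
\]
Since $|A|+|B|+(|A||B|)^{2/3}=O(q^{20/3})$, the hypothesis holds for large $q$. The conjecture then predicts $\Omega(q^{12})$ cycles of length $6$.

A $6$-cycle consists of three distinct points and three copies of lines. The three underlying lines cannot be distinct, because the incidence graph has no $6$-cycle. So two of them coincide, and that line contains all three points. Two points lie on at most one line, so the third line is the same one. There are $O(q^5)$ lines, and each gives $O(q^3\cdot q^3)$ cycles. Hence $t_6(G)=O(q^{11})$.
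\end{proof}

\end{document}
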